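\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\abs}[1]{\left\lvert #1 \right\rvert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}
\DeclareMathOperator{\HC}{HC}
\DeclareMathOperator{\UW}{UW}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[Hausdorff content and small triangulations]{Hausdorff content and small triangulations\\ of projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Urysohn $(m-1)$-width of a compact metric space is at most a constant $c(m)$ times the $m$th root of its $m$-dimensional Hausdorff content. We show that $c(m)$ cannot be independent of $m$, even for Riemannian metrics on $\RP^m$. The examples come from triangulations of $\RP^m$ that have subexponentially many vertices and arbitrarily large systole. We also show that the smallest simplicial complex homotopy equivalent to $\RP^m$ has $\exp\Theta(\sqrt m)$ vertices.
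\end{abstract}

\maketitle

\section{Introduction}

Our main goal is the following theorem, in which $\UW_{m-1}$ denotes Urysohn width, $\HC_m$ denotes Hausdorff content, and $\sys$ denotes the length of a shortest non-contractible loop.

\begin{theorem}\label{thm:content}
There are Riemannian manifolds $X_m$, diffeomorphic to $\RP^m$, such that as $m \to \infty$,
\[2\UW_{m-1}(X_m) \geq \sys(X_m) \geq (1-o(1))\,\frac{\log m}{\log\log m}\cdot \HC_m(X_m)^{1/m}.\]
In particular, neither the Urysohn width nor the systole of a closed essential $m$-manifold is bounded by an absolute constant times $\HC_m^{1/m}$.
\end{theorem}

The theorem answers a question about the constants in systolic geometry. Gromov proves in~\cite{gromov83} that the systole of a closed essential $m$-manifold is at most a dimensional constant times $\Vol^{1/m}$, and Guth proves in~\cite{guth17} the same bound for Urysohn width. Liokumovich, Lishak, Nabutovsky, and Rotman show in~\cite{llnr22} that volume can be replaced by Hausdorff content: every compact metric space $X$ satisfies
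\[\UW_{m-1}(X) \leq c(m)\cdot \HC_m(X)^{1/m}.\]
Papasoglu gives a short proof in~\cite{papasoglu20}, and Nabutovsky refines it in~\cite{nabutovsky22} to get $c(m) = O(m)$. These papers leave open whether $c(m)$ has to grow at all. A bounded $c(m)$ would imply the systolic inequality with a constant of the optimal order $\sqrt m$, because $\HC_m$ is at most the volume divided by the volume of the Euclidean unit ball. Theorem~\ref{thm:content} shows that $c(m)$ is unbounded. It gives no obstruction to the inequality for volume.

We deduce it from a statement about triangulations. The \textbf{\textit{edge systole}} of a simplicial complex is the least number of edges in a non-contractible edge loop. Avvakumov, Balitskiy, Bukh, and Karasev prove in~\cite{abbk} that an essential $m$-dimensional complex of edge systole $s$ has at least about $(s/2)^m/m!$ vertices. The second part of the next theorem shows that $m!$ cannot be replaced there by any exponential $C^m$.

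\begin{theorem}\label{thm:triangulation}
The following hold as $m \to \infty$.
\begin{enumerate}[(1)]
\item For each fixed $r \geq 2$, there is a triangulation of $\RP^m$ with edge systole greater than $r$ and with at most
\[\exp\left((2 + r\log 4r + o(1))\cdot m^{1-1/r}(\log m)^{1/r}\right)\]
vertices.
\item There is a triangulation of $\RP^m$ with $e^{o(m)}$ vertices and with edge systole at least $(1-o(1))\log m/\log\log m$.
\end{enumerate}
Each of these triangulations is the antipodal quotient of the boundary of a centrally symmetric simplicial polytope.
\end{theorem}

The closest earlier work is on the case $r = 2$, where the condition on the systole is automatic. Adiprasito, Avvakumov, and Karasev construct the first subexponential triangulations of $\RP^m$ in~\cite{aak22}, and Frankl, Pach, and P\'alv\"olgyi reduce the number of vertices to $\exp O(\sqrt{m\log m})$ in~\cite{fpp22}. We take two ideas from~\cite{aak22}: to look for a centrally symmetric polytope, and to let each vertex see all of one block of coordinates and a little of every other block. What is new is that the systole can be arbitrarily large.

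For $r = 2$ we can remove the logarithm if we ask only for the right homotopy type. The \textbf{\textit{covering type}} $\ct(X)$ of Karoubi and Weibel~\cite{kw16} is the least number of vertices in a simplicial complex homotopy equivalent to $X$.

\begin{theorem}\label{thm:ct}
Let $m \geq 1$ and $k = \lceil\sqrt{m+1}\rceil$. Then
\[\tfrac12 e^{\sqrt m/2} \leq \ct(\RP^m) \leq 4k^4\cdot 24^k.\]
In particular, $\log \ct(\RP^m) = \Theta(\sqrt m)$.
\end{theorem}

Here the new part is the upper bound. A lower bound of this order for triangulations of $\RP^m$ appears in the recent preprint~\cite{frick26}, which I cite from memory. We include a short proof of the version stated above.

Some gaps remain. We do not determine the order of growth of the best constant $c(m)$, and I do not know whether the exponent $1-1/r$ is optimal for $r \geq 3$. The complexes in Theorem~\ref{thm:ct} are not manifolds, so for triangulations of $\RP^m$ itself a factor of $\sqrt{\log m}$ in the exponent is still undecided.

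Section~\ref{sec:background} reduces Theorems~\ref{thm:content} and~\ref{thm:triangulation} to finding a suitable polyhedral norm. Section~\ref{sec:proof} constructs the norm and proves both theorems. Section~\ref{sec:ct} proves Theorem~\ref{thm:ct}.

\section{Preliminaries on triangulations of projective space}\label{sec:background}

This section has two reductions. The first passes from a norm to a triangulation, and the second passes from a triangulation to a Riemannian metric. We assume here that $m \geq 2$ and $r \geq 2$. All logarithms in the paper are natural.

\subsection{Triangulating by a polyhedral norm}

Let $\mathcal L$ be a finite set of linear functions on $\R^{m+1}$ such that $\Vert x\Vert = \max_{\ell\in\mathcal L}\ell(x)$ is a norm. The \textbf{\textit{cell}} of $\ell \in \mathcal L$ is the cone
\[C_\ell = \{x \neq 0 : \ell(x) = \Vert x\Vert\}.\]
An \textbf{\textit{antipodal chain}} of length $r$ is a sequence of points $x^0, \ldots, x^r$ with $x^r = -x^0$, such that every two consecutive points lie in a common cell. Repetitions are allowed.

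\begin{lemma}\label{lem:polytope}
Suppose that there is no antipodal chain of length $r$. Then there is a centrally symmetric simplicial $(m+1)$-polytope $P$, with at most $\#\mathcal L$ vertices, in which every edge path from a vertex to its antipode has more than $r$ edges. The antipodal quotient of $\partial P$ is a triangulation of $\RP^m$ with edge systole greater than $r$.
\end{lemma}

\begin{proof}
The convex hull $P_0$ of $\mathcal L$ is the dual unit ball, so it is centrally symmetric. A set of its vertices lies on a common proper face exactly when their cells have a common point. Suppose that $v_0, \ldots, v_r$ are vertices with $v_r = -v_0$, and that every two consecutive ones lie on a common proper face. Choose $x^j \in C_{v_j}\cap C_{v_{j+1}}$ for $0 \leq j < r$, and put $x^r = -x^0$, which lies in $C_{v_r}$. This is an antipodal chain of length $r$, so no such sequence of vertices exists.

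Move the vertices of $P_0$ slightly, keeping antipodal pairs antipodal, and let $P$ be their convex hull. No facet of $P$ contains an antipodal pair, because the origin is an interior point. For a generic motion, no $m+2$ of the points lie on an affine hyperplane unless they include an antipodal pair, so $P$ is simplicial. If the motion is small enough, then vertices on a common proper face of $P$ come from vertices on a common proper face of $P_0$, as we see by taking limits of supporting hyperplanes. This gives the claim about edge paths.

In particular, antipodal vertices are at distance at least $3$. Thus each simplex of $\partial P$ embeds in the quotient, and two simplices with the same image vertex set are equal or antipodal. So the quotient is a simplicial complex. Its non-contractible edge loops are the images of the edge paths that join antipodal vertices.
\end{proof}

\subsection{From a triangulation to a metric}

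Let $X$ be a compact metric space. Its \textbf{\textit{Hausdorff content}} $\HC_m(X)$ is the infimum of $\sum_i \rho_i^m$ over all covers of $X$ by balls, where the $\rho_i$ are the radii. Its \textbf{\textit{Urysohn width}} $\UW_{m-1}(X)$ is the infimum of the numbers $W$ such that $X$ has a finite open cover of multiplicity at most $m$ by sets of diameter at most $W$. The following comparison is standard; compare~\cite{gromov83, nabutovsky22}.

\begin{lemma}\label{lem:width}
If $X$ is $\RP^m$ with any Riemannian metric, then $2\UW_{m-1}(X) \geq \sys(X)$.
\end{lemma}

\begin{proof}
In the double cover, the distance from each point to its antipode is at least $\sys(X)$. So the cover is trivial over every open ball of radius $\sys(X)/2$, and hence over every open set of diameter less than $\sys(X)/2$. Suppose that finitely many such sets cover $X$ with multiplicity at most $m$. Map $X$ to their nerve by a partition of unity, and pull back the open vertex stars of the barycentric subdivision. Grouping the stars by the dimension of the corresponding face, we obtain $m$ families, each consisting of disjoint open sets over which the double cover is trivial. Thus $X$ is a union of $m$ open sets on which the generator $w \in H^1(X;\mathbb Z_2)$ vanishes. This implies $w^m = 0$, a contradiction.
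\end{proof}

The next lemma turns the number of vertices into a bound on Hausdorff content, with no loss depending on the dimension.

\begin{lemma}\label{lem:metric}
Let $P$ be as in Lemma~\ref{lem:polytope}, with $2N$ vertices. For every $\delta > 0$ there is a Riemannian manifold $X$, diffeomorphic to $\RP^m$, with
\[\sys(X) \geq \frac{\pi r}{2} \qquad\text{and}\qquad \HC_m(X) \leq N\left(\frac\pi2 + \delta\right)^m.\]
\end{lemma}

\begin{proof}
Identify $\partial P$ with $S^m$ by radial projection, and let $V$ be the vertex set. Let $\Phi$ send each point of $S^m$ to its vector of barycentric coordinates in $\R^V$, rescaled to have Euclidean length $1$. On each facet, pulling back by $\Phi$ gives a metric $h$ isometric to an orthant of the unit $m$-sphere, which is convex and has diameter $\pi/2$. Choose a multiple $g_0$ of the round metric such that $g_0 \geq h$ on every facet.

In the interior of each facet, choose a compact $h$-convex set that comes within $g_0$-distance $\delta/2$ of every point of the facet. Let $\chi \colon S^m \to [0,1]$ be a smooth even function that is $0$ on these sets and $1$ near the $(m-1)$-skeleton. Then $g = \chi g_0 + (1-\chi)h$ is a smooth, antipodally invariant metric with $h \leq g \leq g_0$. Let $X$ be its quotient. Each facet has $g$-diameter at most $\pi/2 + \delta$, so the closed balls of this radius around the $N$ vertices cover $X$. This proves the bound on content.

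The map $\Phi$ is $1$-Lipschitz from $(S^m, g)$ to the unit sphere of $\R^V$. So if two points are at distance less than $\pi/2$, their images have positive inner product, which means that the smallest simplices containing the two points share a vertex. Suppose that a path of length less than $\pi r/2$ joins a point to its antipode. Cut it into $r$ equal pieces at points $y_0, \ldots, y_r = -y_0$, and for $1 \leq j \leq r$ let $v_j$ be a vertex shared in this way by $y_{j-1}$ and $y_j$. In the sequence $v_1, \ldots, v_r, -v_1$, consecutive vertices are equal or adjacent. This contradicts the property of $P$, so $\sys(X) \geq \pi r/2$.
\end{proof}

\section{Main proof}\label{sec:proof}

\subsection{The idea of nested blocks}

We first describe the construction informally. Think of a cell as a partial record of a point $x$ on the boundary of the cube $[-1,1]^n$. If each cell records every coordinate to within $1/(2r)$, then no chain of $r$ cells leads from $x$ to $-x$. However, there are exponentially many such records. To rule out a given chain, it is enough to have one coordinate that is recorded by all $r$ cells and is large somewhere along the chain.

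Divide the coordinates into $q$ blocks, divide each block into $q$ smaller blocks, and continue for $r$ levels, ending with single coordinates. Inside every block, a cell selects one sub-block and records all the coordinates in it. Altogether it records at most a fraction $r/q$ of the coordinates. Still, any $r$ cells record a common coordinate: follow the selection of the first cell at the first level, the selection of the second cell at the second level, and so on. This is a version of the familiar fact that $r$ axis-parallel hyperplanes in different directions meet in an $r$-dimensional grid.

To make the common coordinate large, we have each cell select a sub-block on which $x$ is nearly as large as it is on the whole block. Each cell of the chain then passes a smaller block to the next one, and $x$ is still large on that block. It remains to arrange that the cells are those of a norm.

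\subsection{Constructing the norm}

We allow a different number of sub-blocks at the last level, which improves the power of $\log m$ in Theorem~\ref{thm:triangulation}.

\begin{definition}\label{def}
Fix integers $r \geq 2$ and $p \geq q \geq 2$, and let $n = pq^{r-1}$. The only \textbf{\textit{block}} of level $0$ is $\{1, \ldots, n\}$. Each block of level $j < r-1$ is partitioned into $q$ equal blocks of level $j+1$, called its \textbf{\textit{children}}. The children of a block of level $r-1$ are its $p$ singletons. We let $\mathcal A$ be the set of blocks of level less than $r$.

For $x \in \R^n$, a block $a$, and an index $i$, we put
\[M(x) = \max_{1 \leq i \leq n}\abs{x_i}, \qquad M_a(x) = \max_{i \in a}\abs{x_i}, \qquad g_i(x) = \sum_{t=0}^{2r-1}\max\left(\abs{x_i}, \frac{t}{2r}M(x)\right).\]
With $\eta = 1/(16r^2n)$, we define
\[F_c(x) = M_c(x) + \eta\sum_{i \in c}g_i(x), \qquad \Vert x\Vert = \sum_{a \in \mathcal A}\ \max_{c \text{ a child of } a}F_c(x).\]
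\end{definition}

The function $\Vert\cdot\Vert$ is convex, even, positively homogeneous, and at least $M$, so it is a norm. The next lemma counts its cells and says what each one records.

\begin{lemma}\label{lem:cells}
The norm of Definition~\ref{def} is the maximum of a set $\mathcal L$ of linear functions with
\[\#\mathcal L \leq (2n)^{1+2n/p}\,(4r)^{rn/q}.\]
For each $\ell \in \mathcal L$ we can select a child $c_\ell(a)$ of every $a \in \mathcal A$, such that whenever $x, y \in C_\ell$ and $M(x) = M(y) = 1$, the following hold.
\begin{enumerate}[(1)]
\item $M_{c_\ell(a)}(x) \geq M_a(x) - \frac{1}{8r}$.
\item $\abs{x_i - y_i} \leq \frac{1}{2r}$ for every $i \in c_\ell(a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We specify a linear function by the following data:
\begin{itemize}
\item an index $i_0$ and a sign $\epsilon_0$;
\item for each $a \in \mathcal A$, an index $i_a \in a$ and a sign $\epsilon_a$, where we write $c(a)$ for the child of $a$ that contains $i_a$;
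\item for each $i \in \bigcup_a c(a)$, a sign $\sigma_i$ and an integer $t_i \in \{0, \ldots, 2r-1\}$.
\end{itemize}
We have $\#\mathcal A = 1 + q + \cdots + q^{r-1} \leq 2n/p$. At each of the $r$ levels, the selected children contain at most $n/q$ indices in total. So the number of choices is at most the stated bound. Given the data, we put
\begin{align*}
\widehat g_i(x) &= \sum_{t=0}^{t_i}\sigma_ix_i + \sum_{t=t_i+1}^{2r-1}\frac{t}{2r}\epsilon_0x_{i_0},\\
\ell(x) &= \sum_{a \in \mathcal A}\Bigl(\epsilon_ax_{i_a} + \eta\sum_{i \in c(a)}\widehat g_i(x)\Bigr),
\end{align*}
and we take $c_\ell = c$. If several choices give the same $\ell$, we keep one of them.

The formula for $\ell$ comes from the formula for the norm by replacing each maximum by a linear function that it dominates. Thus $\ell(x) \leq \Vert x\Vert$, with equality exactly when every one of these replacements is an equality at $x$. For any $x \neq 0$ we can choose the data to make this happen. Namely, we take $\epsilon_0x_{i_0} = M(x)$, let $c(a)$ maximize $F_c(x)$, take $\epsilon_ax_{i_a} = M_{c(a)}(x)$ and $\sigma_ix_i = \abs{x_i}$, and let $t_i$ be the greatest $t \leq 2r-1$ with $\frac{t}{2r}M(x) \leq \abs{x_i}$. So the norm is the maximum of these functions.

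Now let $x \in C_\ell$ with $M(x) = 1$. Then $c(a)$ maximizes $F_c(x)$ among the children of $a$. Because $0 \leq g_i(x) \leq 2r$, we obtain
\[M_a(x) \leq F_{c(a)}(x) \leq M_{c(a)}(x) + 2rn\eta = M_{c(a)}(x) + \frac1{8r},\]
which is (1). For $i \in c(a)$, equality in the term $t = t_i$ of $g_i$ gives $\sigma_ix_i \geq t_i/(2r)$. If $t_i < 2r-1$, equality in the term $t = t_i+1$ gives $\abs{x_i} \leq (t_i+1)/(2r)$, and if $t_i = 2r-1$, the same bound follows from $M(x) = 1$. So $x_i$ lies in an interval of length $1/(2r)$ that depends only on $\ell$ and $i$, which gives (2).
\end{proof}

We can now follow a chain of cells down through the levels.

\begin{lemma}\label{lem:chain}
The set $\mathcal L$ of Lemma~\ref{lem:cells} has no antipodal chain of length $r$.
\end{lemma}

\begin{proof}
Suppose that $x^0, \ldots, x^r$ is such a chain, with $x^{j-1}, x^j \in C_{\ell_j}$. Cells are cones, so we may assume that $M(x^j) = 1$ for all $j$. Let $a_0 = \{1, \ldots, n\}$, and define $a_j = c_{\ell_j}(a_{j-1})$ for $j = 1, \ldots, r$. These blocks are nested, and $a_r$ is a singleton $\{i\}$.

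Applying part (2) and then part (1) of Lemma~\ref{lem:cells} to $\ell_j$ gives
\[M_{a_j}(x^j) \geq M_{a_j}(x^{j-1}) - \frac1{2r} \geq M_{a_{j-1}}(x^{j-1}) - \frac{5}{8r}.\]
Starting from $M_{a_0}(x^0) = 1$, we conclude that $\abs{x_i^r} \geq 3/8$. On the other hand, $i$ belongs to every $a_j$, so part (2) gives $\lvert x_i^j - x_i^{j-1}\rvert \leq 1/(2r)$ for every $j$. Since $x^r = -x^0$, we have
\[\frac34 \leq 2\abs{x_i^r} = \abs{x_i^r - x_i^0} \leq \frac12,\]
which is a contradiction.
\end{proof}

Both theorems now follow by choosing the parameters.

\begin{proof}[Proof of Theorem~\ref{thm:triangulation}]
Suppose that $n = pq^{r-1} \geq m+1$, and restrict $\mathcal L$ to a subspace $\R^{m+1} \subseteq \R^n$. An antipodal chain for the restriction would be one for $\mathcal L$. So Lemmas~\ref{lem:polytope}, \ref{lem:cells}, and~\ref{lem:chain} give a triangulation of $\RP^m$ of the required form, with edge systole greater than $r$, whose number $N$ of vertices satisfies
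\begin{equation}\label{eq:count}
\log N \leq \left(1 + \frac{2n}{p}\right)\log 2n + \frac{rn}{q}\log 4r.
\end{equation}

For (1), we take
\[s = \lceil\log m\rceil, \qquad q = \left\lceil\left(\frac{m+1}{s}\right)^{1/r}\right\rceil, \qquad p = sq.\]
Then $m+1 \leq n = (1+o(1))m$ and $n/q = (1+o(1))m^{1-1/r}(\log m)^{1/r}$. The right side of~\eqref{eq:count} is $(2 + r\log 4r + o(1))\,n/q$, as claimed.

For (2), we take
\[r = \left\lfloor\frac{\log m}{\log\log m + \log\log\log m}\right\rfloor, \qquad Q = (m+1)^{1/r}, \qquad p = q = \lceil Q\rceil.\]
Then $Q \geq \log m\cdot\log\log m$, and so
\[m+1 \leq n = q^r \leq (m+1)e^{r/Q} = (1+o(1))m.\]
Both $\log 2n$ and $r\log 4r$ are $O(\log m)$. Thus~\eqref{eq:count} gives $\log N = O(m/\log\log m)$, which is $o(m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:content}]
Apply Lemma~\ref{lem:metric} with $\delta = 1/m$ to the polytope constructed for part (2) of Theorem~\ref{thm:triangulation}. The resulting manifold $X_m$ satisfies
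\[\frac{\sys(X_m)}{\HC_m(X_m)^{1/m}} \geq \frac{\pi/2}{\pi/2 + 1/m}\cdot\frac{r}{N^{1/m}} = (1-o(1))\frac{\log m}{\log\log m}.\]
Lemma~\ref{lem:width} gives the remaining inequality.
\end{proof}

\section{Covering type}\label{sec:ct}

When $r = 2$, the logarithm in Theorem~\ref{thm:triangulation} is the cost of naming one large coordinate in each block. In this section we avoid that cost. We replace the coordinates by a redundant family of linear functions, half of which are large on any given vector, so that a short random list contains a good choice for all blocks at once. The price is that the cells overlap, and we get a good cover in place of a triangulation.

\begin{lemma}\label{lem:cover}
If $k^2 \geq m+1$, then $\RP^m$ has a cover by at most $4k^4\cdot24^k$ open sets, all of whose nonempty intersections are contractible.
\end{lemma}

\begin{proof}
We write $x \in \R^{k^2}$ as $(x_{(1)}, \ldots, x_{(k)})$ with blocks $x_{(a)} \in \R^k$, and we write $\abs{\,\cdot\,}_\infty$ for the maximum norm. Let $\Lambda$ be a set of $2k$ linear functions on $\R^k$, any $k$ of which are independent. At most $k-1$ of them vanish on a nonzero vector. So by compactness there is $\delta > 0$ such that for every $y \in \R^k$, at least $k$ functions $\ell \in \Lambda$ satisfy $\abs{\ell(y)} \geq \delta\abs{y}_\infty$.

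There is a set $\mathcal T \subseteq \Lambda^k$ of size at most $2k^2\cdot2^k$ that meets every product of $k$-element subsets of $\Lambda$. Indeed, a list of that many independent uniform tuples misses a given product with probability at most $e^{-2k^2}$, and there are at most $2^{2k^2}$ products.

We specify an open set by choosing an index $i$, a sign $\epsilon$, a tuple $(\ell_1, \ldots, \ell_k) \in \mathcal T$, a vector $\tau \in \{-1,0,1\}^k$, and a vector $\sigma \in \{-1,1\}^\Lambda$. There are at most $4k^4\cdot 24^k$ choices. Let $b$ be the block containing $i$, let $t(x) = \epsilon x_i$, and let $U$ consist of the points $x$ such that
\begin{enumerate}[(i)]
\item $\abs{x}_\infty < 2t(x)$;
\item $\lvert x_{(a)}\rvert_\infty < t(x)/2$ whenever $\tau_a = 0$;
\item $\tau_a\ell_a(x_{(a)}) > \delta t(x)/4$ whenever $\tau_a \neq 0$;
\item $\sigma_\ell\,\ell(x_{(b)}) > -\delta t(x)/8$ for every $\ell \in \Lambda$.
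\end{enumerate}
Each $U$ is an open convex cone on which $0 < t(x) \leq \abs{x}_\infty < 2t(x)$, and the family of these cones is closed under $U \mapsto -U$.

The cones cover $\R^{k^2}\setminus\{0\}$. Given $x \neq 0$, choose $i$ and $\epsilon$ so that $t(x) = \abs{x}_\infty$, and put $\tau_a = 0$ for the blocks that satisfy the inequality in (ii). On each other block, at least $k$ functions in $\Lambda$ have absolute value at least $\delta t(x)/2$. So some tuple in $\mathcal T$ satisfies (iii) for suitable signs $\tau_a$. Finally, choose $\sigma$ to make the left side of (iv) nonnegative.

We claim that if two of the cones $U$ and $U'$ meet, then $U$ and $-U'$ are disjoint. We use primes for the data of $U'$. At a point $x \in U \cap U'$ we have
\[\lvert x_{(b')}\rvert_\infty \geq t'(x) > \abs{x}_\infty/2 \geq t(x)/2,\]
so $\tau_{b'} \neq 0$ by (ii). Put $f(z) = \tau_{b'}\ell_{b'}(z_{(b')})$. By (iii), we have $f(z) > \delta\abs{z}_\infty/8$ on $U$. By (iv), there is a sign $\kappa$ such that $\kappa f(z) > -\delta\abs{z}_\infty/8$ on $U'$. Evaluating at $x$ shows that $\kappa = 1$. Hence $f(z) < \delta\abs{z}_\infty/8$ on $-U'$, which proves the claim.

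Now intersect the cones with a subspace $\R^{m+1}$, and project to $\RP^m$. If the images of several cones have a common point, we can change their signs so that the cones themselves have a common point. By the claim, the intersection of the images is then the image of the intersection. That image is homeomorphic to the slice of the intersection by $t = 1$, which is convex.
\end{proof}

For the lower bound we use Morse theory. The function we use is a quadratic form of the kind introduced by Motzkin and Straus~\cite{ms65}, plus a small multiple of entropy.

\begin{lemma}\label{lem:lower}
Let $K$ be a simplicial complex with $N$ vertices, and suppose that $w \in H^1(K;\mathbb Z_2)$ satisfies $w^m \neq 0$. Then $m \leq 4(\log 2N)^2$.
\end{lemma}

\begin{proof}
Let $\widetilde K$ be the double cover corresponding to $w$, with vertex set $V$ and deck transformation $v \mapsto \overline v$. We view $\widetilde K$ as a subcomplex of the simplex $\Delta$ of probability vectors on $V$. Put $A_{uv} = 1$ if $u$ and $v$ are equal or adjacent, and $A_{uv} = -1$ otherwise. Because $K$ is simplicial, we have $A_{uv} + A_{u\overline v} \leq 0$. Fix $\lambda > \log 2N$, and define an invariant function on $\Delta$ by
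\[F(\mu) = \sum_{u,v}A_{uv}\mu_u\mu_v - \frac1\lambda\sum_v\mu_v\log\mu_v.\]
On $\widetilde K$ we have $F \geq 1$. At a fixed point of the involution the first sum is nonpositive, so $F \leq (\log 2N)/\lambda < 1$.

Choose $c$ strictly between $(\log 2N)/\lambda$ and $1$. Shrink $\widetilde K$ slightly toward the barycenter, so that it lies in the interior of $\Delta$ and still has $F > c$. For small $\gamma > 0$, the function $G(\mu) = F(\mu) + \gamma\sum_v\log\mu_v$ also exceeds $c$ on this copy of $\widetilde K$. It is at most $F$, and it tends to $-\infty$ at the boundary of $\Delta$. After increasing $c$ slightly to a regular value, the set $W = \{G \geq c\}$ is a compact manifold with boundary. It contains the copy of $\widetilde K$, and the involution acts freely on it.

At any $\mu \in W$, write a tangent vector as $\xi_v = \sqrt{\mu_v}\,z_v$, and put $B_{uv} = \sqrt{\mu_u\mu_v}\,A_{uv}$. The last term of $G$ is concave, so
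\[D^2G(\xi,\xi) \leq 2\langle Bz, z\rangle - \frac1\lambda\langle z, z\rangle.\]
Since $\sum_{u,v}B_{uv}^2 = 1$, at most $4\lambda^2$ eigenvalues of $B$ are greater than or equal to $1/(2\lambda)$. So $D^2G$ is negative definite on a subspace of codimension at most $4\lambda^2$.

By compactness, this property survives a $C^2$-small perturbation. We choose one, supported away from the boundary, that makes $G$ a Morse function on $W/\mathbb Z_2$. Every critical point of $-G$ then has index at most $4\lambda^2$, so $W/\mathbb Z_2$ has the homotopy type of a complex of dimension at most $4\lambda^2$. The class $w$ is pulled back from $W/\mathbb Z_2$, so $m \leq 4\lambda^2$. Letting $\lambda$ decrease to $\log 2N$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ct}]
The nerve theorem~\cite[Corollary 4G.3]{hatcher02} says that a paracompact space is homotopy equivalent to the nerve of any open cover whose nonempty finite intersections are contractible. So Lemma~\ref{lem:cover} gives the upper bound. Any complex homotopy equivalent to $\RP^m$ has a class $w$ with $w^m \neq 0$, so Lemma~\ref{lem:lower} gives the lower bound.
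\end{proof}

\end{document}
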